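\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bz}{\mathbf z}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Instability of Prandtl--Batchelor flows on a disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional Navier--Stokes equations in the unit disk with viscosity $\e^2$ and tangential wall velocity $1+\eta\varpi(\theta)$. For small $\eta$ there is a steady solution, the Prandtl--Batchelor flow, whose inviscid limit is the rigid rotation given by the Batchelor--Wood formula. We prove that, for a set of smooth profiles $\varpi$ which is open and dense in the uniform norm, this flow is linearly and nonlinearly unstable whenever $\e<c\eta$. There are at least $c/\eta$ unstable eigenvalues, and their real parts stay away from zero as $\e\to0$. For every $\varpi$, the same flow attracts all solutions when $\e\ge C\eta$, so stability is lost at a viscosity of order $\eta^2$. The same profiles generate time-periodic Stokes layers over a flat wall which have growing Floquet modes at all large Reynolds numbers. Both instabilities come from a Floquet instability of the linearized Prandtl equation, which we obtain from a growing self-similar mode in the wake of a short pulse of the wall velocity.
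\end{abstract}

\maketitle

\section{Introduction}

\subsection{Prandtl--Batchelor selection and the question of stability}

Inside an eddy of a steady planar flow, a small viscosity acts for an unlimited time and makes the vorticity uniform. This is the principle of Prandtl \cite{P} and Batchelor \cite{B}. In a disk, the remaining constant is fixed by the rule of Batchelor and Wood \cite{B,W}, found also by Feynman and Lagerstrom \cite{FL}: the square of the limiting speed at the wall equals the mean square of the prescribed speed.

The principle is meant to predict the state that a fluid adopts at high Reynolds number. However, it concerns steady solutions only, and a steady solution can be observed only if it is stable. When the wall speed is constant there is no difficulty, since rigid rotation attracts every solution at every viscosity. Drivas, Iyer and Nguyen \cite[Theorem 1 and Question 1]{DIN} proved this and asked what happens for a non-constant wall speed. They noted that asymptotic stability might survive for nearby data, but that the issue is delicate.

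We show that, for a generic direction of perturbation of the wall speed, it does not survive. However small the perturbation is, the selected steady flow is unstable at all sufficiently high Reynolds numbers.

\subsection{The model}

Let $B$ be the unit disk, with polar coordinates $(r,\theta)$, unit vectors $\bn,\bt$, and $x^\perp=r\bt$. We study
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\p_t\bu+\bu\cdot\nabla\bu+\nabla p=\e^2\Delta\bu,\qquad \nabla\cdot\bu=0\quad\text{in }B,\\
&\bu|_{\p B}=(1+\eta\varpi(\theta))\bt .
\end{aligned}\right.
\end{equation}
Here $\eta>0$ is small, and $\varpi$ belongs to the space $\mathcal S$ of smooth real functions on $\T=\R/2\pi\mathbb Z$ with zero mean. The linearization at a steady solution $\bu^s$ is
\[
\mathcal L\bz=\mathbb P\big(\e^2\Delta\bz-\bu^s\cdot\nabla\bz-\bz\cdot\nabla\bu^s\big),\qquad \nabla\cdot\bz=0,\quad \bz|_{\p B}=0,
\]
where $\mathbb P$ is the Leray projection. In the variable $Y=(1-r)/\e$, the boundary layer is, to first order in $\eta$, equal to $\eta U_\varpi\bt$, where
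\begin{equation}\label{Stokes}
U_\varpi(\theta,Y)=\sum_{n\ne0}\varpi_ne^{in\theta-\sqrt{in}\,Y},\qquad \re\sqrt{in}>0 .
\end{equation}
If $\theta$ is read as time, this is the Stokes layer over a flat wall that oscillates with velocity $\varpi$.

\subsection{Steady flows and unstable boundary layers}

Kim \cite{K} solved the periodic Prandtl problem on the disk for small $\eta$. Fei, Gao, Lin and Tao \cite{FGLT} then constructed steady solutions of \eqref{NS} which converge to the Batchelor--Wood rotation. Their result has been extended to an annulus \cite{FGLT2}, and, by Chen, Fei, Lin and Zhao \cite{CFLZ}, to a disk with a point vortex at its center. Recent work treats magnetohydrodynamics \cite{GLZ} and counter-moving walls \cite{JT}. Periodic Prandtl layers on non-circular domains were constructed in \cite{DIN}, and Gui, Xie and Xu \cite{GXX} classified locally strong inviscid limits of steady solutions. The stability estimates in these constructions concern the steady equations. To our knowledge, the dynamical stability of the solutions at small viscosity has not been determined.

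Growing modes for boundary layers are known mainly for parallel profiles frozen in time, as in the work of Grenier, Guo and Nguyen \cite{GGN}. Profiles that evolve freely give growth over short times \cite{Gr}. For the linearized Prandtl equation, G\'erard-Varet and Dormy \cite{GVD} proved rapid growth at a non-degenerate extremum of the profile, following the formal analysis in \cite{CHT}. De Anna and Kortum \cite{DK} related this mechanism to the harmonic oscillator.

None of these results produces an eigenvalue for a closed layer. The difference is familiar for the sinusoidal Stokes layer, whose instantaneous profiles are strongly unstable while the first Floquet computations found stability \cite{vKD}. Blennerhassett and Bassom \cite{BB} later found a growing Floquet mode numerically. Asymptotic arguments of Cowley and Hall \cite{Co,Ha} suggest that it disappears again at very high Reynolds numbers. Computations in \cite{TBBD} show that small high-frequency components of the wall motion are destabilizing. We know of no earlier proof of Floquet instability for a Stokes layer with any waveform.

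\subsection{Main results}

The first theorem describes the steady flow for all viscosities $\e^2\le1$ and gives the stable range.

\begin{Theorem}\label{thm1}
Let $\varpi\in\mathcal S$. There are $\eta_0,C_0>0$ such that, for $0<\eta<\eta_0$ and $0<\e\le1$, problem \eqref{NS} has a smooth steady solution $\bu^s$ with the following properties.
\begin{enumerate}
\item[(a)] As $\e\to0$ with $\eta$ fixed, $\bu^s$ converges locally uniformly in $B$ to
\[
\Big(1+\frac{\eta^2}{2\pi}\int_0^{2\pi}\varpi^2\,d\theta\Big)^{1/2}x^\perp .
\]
For small $\e$, it coincides with the solution constructed in \cite{FGLT}.
\item[(b)] If $\e\ge C_0\eta$, every finite-energy solution of \eqref{NS} converges to $\bu^s$ exponentially in $L^2(B)$ as $t\to\infty$.
\end{enumerate}
\end{Theorem}

Our main result is the following.

\begin{Theorem}\label{thm2}
There is a set $\mathcal U\subset\mathcal S$, open in the uniform norm and dense in the $C^\alpha$ norm for every $\alpha<\frac12$, with the following property. For each $\varpi\in\mathcal U$ there are $c,\gamma>0$ such that, whenever
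\[
0<\eta<c,\qquad 0<\e<c\,\eta,
\]
the linearization $\mathcal L$ at $\bu^s$ has at least $c/\eta$ distinct eigenvalues with $\re\lambda\ge\gamma$. The flow $\bu^s$ is then nonlinearly unstable in $L^2(B)$, and it has an unstable manifold of dimension at least $c/\eta$.
\end{Theorem}

The same set of profiles gives unstable Stokes layers. Consider the Navier--Stokes equations with unit viscosity in the half-plane $\{(x,Y):Y>0\}$, with wall velocity $R\varpi(t)\be_1$. They have the exact time-periodic solution $R\,U_\varpi(t,Y)\be_1$.

\begin{Theorem}\label{thm3}
For each $\varpi\in\mathcal U$ there are $R_0,m,\gamma>0$ such that, for every $R\ge R_0$, the equations linearized at $R\,U_\varpi\be_1$ have a nonzero solution
\[
e^{\mu t+imx/R}\,\bz(t,Y),\qquad \bz\in H^1(\T\times\R_+),\quad \bz|_{Y=0}=0,\quad \re\mu\ge\gamma .
\]
\end{Theorem}

\begin{Remark}
For $\varpi\in\mathcal U$, Theorems \ref{thm1} and \ref{thm2} place the loss of stability between the viscosities $c^2\eta^2$ and $C_0^2\eta^2$. In particular, for each fixed small $\eta$, the limit $\e\to0$ that gives the Batchelor--Wood formula is taken along unstable solutions.
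\end{Remark}

\begin{Remark}
The constants depend on $\varpi$, and the density of $\mathcal U$ is obtained by adding small short-wave components. We do not know whether $\mathcal U$ contains $\cos\theta$, or whether it is dense in $C^\infty$. We do not treat the singular core of \cite{CFLZ}, and we do not describe the state reached after the instability has developed.
\end{Remark}

\subsection{Mathematical difficulties and the main ideas}

A disturbance travels around the disk with the wall and meets every phase of the layer. An extremum of $U_\varpi(\theta,\cdot)$ can amplify it for a while, but the extremum then drifts away from the wall and fades. To obtain an eigenvalue, the amplified disturbance has to be returned to its starting point with a loss smaller than the gain. The proof has four parts.

\smallskip\noindent{\bf (i) Reduction to a Floquet problem.}
For angular wave numbers $M\approx m/\eta$ and $\lambda=-iM+\mu$, the eigenvalue problem converges, as $\eta\to0$ and $\e/\eta\to0$, to the Floquet problem for
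\begin{equation}\label{LP}
\p_tu+im\Big(U_\varpi u-\p_YU_\varpi\int_0^Yu\,dY'\Big)=\p_Y^2u,\qquad u(t,0)=0 .
\end{equation}
Here $\theta$ has been renamed $t$. Neither $\e$ nor $\eta$ appears in \eqref{LP}. A single growing Floquet mode therefore gives instability for all small viscosities.

\smallskip\noindent{\bf (ii) A scale-invariant amplifier.}
A short pulse of the wall velocity leaves behind a dipole solution of the heat equation, of size $1/t$ and thickness $\sqrt t$. For this profile \eqref{LP} is scale invariant. The mechanism of \cite{GVD} then yields an exact solution that grows like $t^\sigma$, with $\re\sigma$ as large as we wish. A pulse of duration $\ell$ thus amplifies by about $\ell^{-\re\sigma}$.

\smallskip\noindent{\bf (iii) Closing the period.}
The next pulse sees only the wall slope of the disturbance, which costs a factor $\ell^{1/2}$. The period map is therefore close to an operator of rank one, with a large eigenvalue, provided that two coupling coefficients do not vanish. We treat the first by an explicit second-order computation, and the second by analyticity in the spacing of the pulses.

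\smallskip\noindent{\bf (iv) Density.}
A rapidly repeated copy of one unstable profile acts in a thin sublayer. There any given smooth profile is nearly uniform, and it only changes a phase.

\subsection{Organization of the paper}

Section 2 constructs the steady solutions. Section 3 proves the Floquet instability of \eqref{LP}. Section 4 connects \eqref{LP} with the Navier--Stokes equations. The theorems are proved in Section 5.

\medskip\noindent{\bf Notation.}
We write $\langle n\rangle=1+|n|$, and $\|\cdot\|_2$ is the $L^2$ norm. The constants $C$ do not depend on $\e$ or $\eta$. On vector fields, $\p_\theta$ differentiates the polar components, so that $x^\perp\cdot\nabla\bz=\p_\theta\bz+\bz^\perp$. For a function $U$ of $Y>0$ we set
\begin{equation}\label{V}
\|U\|_*=\sup_{Y>0}\big(|U|+Y|U_Y|\big),\qquad V[U]u=-i\Big(Uu-U_Y\int_0^Yu\,dY'\Big).
\end{equation}
By Hardy's inequality, for every positive non-increasing weight $\varrho$,
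\begin{equation}\label{Hardy}
\|\varrho\,V[U]u\|_2\le3\|U\|_*\|\varrho u\|_2 .
\end{equation}

\section{Construction of the steady solutions}

We need estimates that are uniform in both $\e$ and $\eta$. For this reason we construct the solution directly from the vorticity equation.

\begin{Proposition}\label{steady}
Let $\varpi\in\mathcal S$. There are $\eta_0,\kappa_0>0$ such that, for $0<\eta<\eta_0$ and $0<\e\le1$, problem \eqref{NS} has a smooth steady solution
\[
\bu^s=\Omega x^\perp+\bw,\qquad \bw=\eta\,q(\theta,Y)\bt+\be ,
\]
where $\Omega$ is constant, $q=0$ for $Y\ge1/(2\e)$, and
\begin{equation}\label{base}
\begin{gathered}
|\Omega-1|\le C\eta^2,\qquad |q|+|q_\theta|+|q_Y|\le Ce^{-\kappa_0Y},\\
|\be|\le C\eta\e,\qquad |\nabla\be|\le C\eta(\e+e^{-\kappa_0Y}).
\end{gathered}
\end{equation}
Moreover,
\begin{equation}\label{qlim}
\sup_\theta\|q(\theta,\cdot)-U_\varpi(\theta,\cdot)\|_*\to0\qquad\text{as }(\e,\eta)\to(0,0).
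\end{equation}
\end{Proposition}

\subsection{The homogeneous solutions}

\begin{Lemma}\label{Bessel}
For $n\ne0$ there is a smooth solution $H_n=h_n(r)e^{in\theta}$ of $(in-\e^2\Delta)H_n=0$ in $B$, with $\int_0^1r^{|n|+1}h_n\,dr=1$, such that
\[
|H_n|+rL^{-1}|\nabla H_n|\le CLe^{-c_0L(1-r)},\qquad L=|n|+|n|^{1/2}/\e .
\]
Here $c_0$ and $C$ are absolute constants. For fixed $n$, we have $\e h_n(1-\e Y)\to\sqrt{in}\,e^{-\sqrt{in}\,Y}$ locally uniformly as $\e\to0$.
\end{Lemma}

\begin{proof}
By conjugation we may take $n\ge1$. Let $h(r)=I_n(\beta r)$, where $\beta=\sqrt{in}/\e$. The positive zeros $j_k$ of the Bessel function $J_n$ are comparable to $n+k$, uniformly in $n$ and $k$. With $\tau=|\beta|^2r^2$, the product formula for $I_n$ gives
\[
\frac{rh'}{h}=n+\sum_{k\ge1}\frac{2i\tau}{i\tau+j_k^2}.
\]
Both the real part and the modulus of the right side are comparable to $n+\sqrt\tau$. Hence $|h(r)|\le|h(1)|e^{-c_0L(1-r)}$ and $r|h'|\le CL|h|$. The equation for $h$ also gives
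\[
\int_0^1r^{n+1}h\,dr=\frac{h'(1)-nh(1)}{\beta^2}=h(1)\sum_{k\ge1}\frac2{\beta^2+j_k^2}.
\]
All terms of the last sum lie in one quadrant, so its modulus is at least $1/(CL)$. Normalizing $h$ proves the bound. The limit follows from $I_n(z)\sim e^z/\sqrt{2\pi z}$ and dominated convergence.
\end{proof}

\subsection{Proof of Proposition \ref{steady}}

Fix $\kappa_0=\frac12\min(c_0,1)$. For $\zeta=\sum_n\zeta_n$, with $\zeta_n=\hat\zeta_n(r)e^{in\theta}$, define
\begin{gather*}
\|h\|_\circ=\int_Be^{\kappa_0Y}|h|\,dx,\qquad N_n(\zeta)=\langle n\rangle\|\zeta_n\|_\circ+\e\|\nabla\zeta_n\|_\circ,\\
\tn\zeta=\sum_n\langle n\rangle^2N_n(\zeta).
\end{gather*}
Let $\bw=\nabla^\perp\psi=w^t\bt+w^n\bn$, where $\Delta\psi=\zeta$ and $\psi|_{\p B}=0$. The $n$th Fourier coefficient of $w^t|_{r=1}$ is $\int_0^1r^{|n|+1}\hat\zeta_n\,dr$. Thus $\Omega x^\perp+\bw$ is a steady solution if
\begin{equation}\label{vort}
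\begin{gathered}
(\p_\theta-\e^2\Delta)\zeta=F:=-(\Omega-1)\p_\theta\zeta-\bw\cdot\nabla\zeta,\\
\Omega=1-\int_0^1r\hat\zeta_0\,dr,\qquad \int_0^1r^{|n|+1}\hat\zeta_n\,dr=\eta\varpi_n\quad(n\ne0).
\end{gathered}
\end{equation}

\smallskip\noindent{\bf Step 1. Bounds for the velocity.}
For $k\ne0$, the radial Green function of the $k$th mode is
\[
\frac1{2|k|}\Big(\frac{r_<}{r_>}\Big)^{|k|}\big(1-r_>^{2|k|}\big),\qquad r_<=\min(r,r'),\quad r_>=\max(r,r').
\]
It gives
\[
|(w^n)_k|\le|k|\int_0^1(1-r')|\hat\zeta_k|\,dr',\qquad
|(w^t)_k|\le\int_0^r|\hat\zeta_k|\,dr'+|k|\int_0^1(1-r')|\hat\zeta_k|\,dr' .
\]
These bounds also hold for $k=0$. Near the origin,
\[
\langle k\rangle\int_0^{1/2}|\hat\zeta_k|\,dr\le C\int_{r<1/2}(|\zeta_k|+|\nabla\zeta_k|)\,dx\le C\e N_k(\zeta).
\]
Therefore
\begin{equation}\label{wn}
|(w^n)_k|\le C\e N_k(\zeta),\qquad |(w^t)_k|\le C(\e+e^{-\kappa_0Y})N_k(\zeta).
\end{equation}
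It follows that $\|\bw_k\cdot\nabla\zeta_l\|_\circ\le CN_k(\zeta)N_l(\zeta)$, and hence
\[
\sum_n\langle n\rangle^2\|F_n\|_\circ\le C\tn\zeta^2 .
\]

\smallskip\noindent{\bf Step 2. The fixed point.}
Let $n\ne0$. Extend $F_n$ by zero and convolve it with the fundamental solution $(2\pi\e^2)^{-1}K_0(\sqrt{in}\,|x|/\e)$. Since $\kappa_0\le\frac12<\re\sqrt{in}$, Young's inequality shows that the resulting particular solution has $N_n\le C\|F_n\|_\circ$. By Lemma \ref{Bessel}, $N_n(H_n)\le C|n|$. Adding a multiple of $H_n$, we obtain $\tilde\zeta_n$ with
\[
(in-\e^2\Delta)\tilde\zeta_n=F_n,\qquad N_n(\tilde\zeta)\le C\big(\|F_n\|_\circ+\eta|n\varpi_n|\big),
\]
which satisfies the integral condition in \eqref{vort}.

Since $\bw\cdot\nabla\zeta=\nabla\cdot(\bw\zeta)$, the zero mode of the equation is solved by
\[
\tilde\zeta_0(r)=\e^{-2}\int_\e^r(w^n\zeta)_0\,dr' .
\]
Fubini's theorem gives $\|\tilde\zeta_0\|_\circ\le C\e\|\nabla\tilde\zeta_0\|_\circ$. Together with \eqref{wn}, this yields $N_0(\tilde\zeta)\le C\tn\zeta^2$.

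Thus $\tilde\zeta=\eta\zeta^{(1)}+\mathcal Q(\zeta,\zeta)$, where $\zeta^{(1)}=\sum\varpi_nH_n$ and $\mathcal Q$ is bilinear. Both $\zeta^{(1)}$ and $\mathcal Q$ are bounded uniformly in $\e$. For small $\eta$, the contraction principle gives a real fixed point with
\[
\tn\zeta\le C\eta,\qquad\tn{\zeta-\eta\zeta^{(1)}}\le C\eta^2,\qquad|\Omega-1|\le C\eta^2 .
\]
The corresponding velocity is an $H^1$ solution of the steady equations, and hence it is smooth.

\smallskip\noindent{\bf Step 3. Pointwise bounds.}
Set $\eta q=\int_{1/2}^r\zeta\,dr'$ for $r\ge\frac12$, and $q=0$ otherwise. For $r\ge\frac12$, the one-dimensional Sobolev inequality gives $\e|\zeta_n|\le Ce^{-\kappa_0Y}N_n(\zeta)$. This proves the bounds for $q$. Lemma \ref{Bessel} and dominated convergence then give \eqref{qlim}.

For $r\ge\frac12$, the bounds for $\be=\bw-\eta q\bt$ follow from \eqref{wn} and the identities
\[
\p_r(w^t-\eta q)=\frac{\p_\theta w^n-w^t}{r},\qquad \p_rw^n=-\frac{w^n+\p_\theta w^t}{r}.
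\]
In the interior, $\e^2\Delta\zeta=\bu^s\cdot\nabla\zeta$ with $|\bu^s|\le C$, and $\|\zeta\|_{L^1(r<4/5)}\le C\eta e^{-\kappa_0/(5\e)}$. Elliptic estimates on balls of radius $\e^2/20$ give $\|\zeta\|_{C^1(r<3/4)}\le C\eta\e$. Hence $|\nabla\bw|\le C\eta\e$ for $r\le\frac12$. \qed

\subsection{Estimates for the convective terms}

Set $\mathcal B\bz=\bw\cdot\nabla\bz+\bz\cdot\nabla\bw$. For divergence-free $\bz$, the field $\bz^\perp$ is a gradient. Hence
\begin{equation}\label{L}
-\mathcal L=\Omega\p_\theta+\e^2A+\mathbb P\mathcal B,
\end{equation}
where $A$ is the Stokes operator with the no-slip condition.

\begin{Lemma}\label{conv}
Let $\bz=u\bt+v\bn\in H^1_0(B)$ be divergence-free. Then
\begin{equation}\label{B}
\mathcal B\bz=\frac\eta r\big(iV[q]\p_\theta u\;\bt+q\,\p_\theta v\;\bn\big)+\mathbf r,\qquad\|\mathbf r\|_2\le C\eta\e\|\nabla\bz\|_2 .
\end{equation}
If $\bz$ is real, then
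\begin{equation}\label{energy}
\Big|\int_B\mathcal B\bz\cdot\bz\,dx\Big|\le C\eta\e\|\p_\theta\bz\|_2\|\nabla\bz\|_2 .
\end{equation}
\end{Lemma}

\begin{proof}
Incompressibility gives $rv=\e\int_0^Y\p_\theta u\,dY'$. By Hardy's inequality,
\begin{equation}\label{H2}
\|e^{-\kappa_0Y}v\|_{L^2(r>1/2)}\le C\e\|\p_\theta u\|_2,\qquad \|\langle Y\rangle^{-1}\bz\|_2\le C\e\|\nabla\bz\|_2 .
\end{equation}
The terms $\eta r^{-1}q\,\p_\theta\bz$ and $\eta v\,\p_rq\,\bt$ of $\mathcal B\bz$ form the main part of \eqref{B}. By \eqref{base}, the other terms are bounded pointwise by
\[
C\eta\big(\e|\nabla\bz|+(\e+e^{-\kappa_0Y})|\bz|\big).
\]
This proves \eqref{B}.

For \eqref{energy}, we have $\int\mathcal B\bz\cdot\bz=-\int(\bz\cdot\nabla\bz)\cdot\bw$ and $|\bw|\le C\eta(\e+e^{-\kappa_0Y})$. Write $\bz=\bz_0+\bz_{\ne}$, where $\bz_0=u_0(r)\bt$ is the zero mode. Then $\|\bz_\ne\|_2\le\|\p_\theta\bz\|_2$ and $\|u_0/r\|_2\le\|\nabla\bz\|_2$. The field $\bz_0\cdot\nabla\bz_0$ is a gradient and contributes nothing. The remaining terms are
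\[
\bz_0\cdot\nabla\bz_\ne=\frac{u_0}r(\p_\theta\bz+\bz_\ne^\perp),\qquad
\bz_\ne\cdot\nabla\bz=\frac{u_\ne}r(\p_\theta\bz+\bz^\perp)+v\p_r\bz .
\]
Their integrals against the weight $\e$ are at most $C\e\|\p_\theta\bz\|_2\|\nabla\bz\|_2$. The weight $e^{-\kappa_0Y}$ is $O(\e)$ for $r\le\frac12$. For $r>\frac12$, we absorb it into $u_0$, $v$, or an undifferentiated factor, and use \eqref{H2}.
\end{proof}

The next lemma serves to identify $\bu^s$. The multiplier $\p_\theta\bz$ in its proof is taken from \cite{FGLT}.

\begin{Lemma}\label{unique}
Let $K\ge1$, and let $\tilde\bu$ be a smooth steady solution of \eqref{NS} such that
\[
|\tilde\bu-\tilde\Omega x^\perp-\tilde q\,\bt|\le K\e,\qquad|\tilde\Omega-1|\le K\eta,\qquad|\tilde q|\le K\eta\langle Y\rangle^{-1},
\]
where $\tilde\Omega$ is constant. If $K\eta$ is sufficiently small, then $\tilde\bu=\bu^s$.
\end{Lemma}

\begin{proof}
The difference $\bz=\tilde\bu-\bu^s$ solves $\mathcal L\bz=\mathbb P(\bz\cdot\nabla\bz)$. Testing with $\bz$ and using \eqref{energy} gives $\e\|\nabla\bz\|_2\le C\eta\|\p_\theta\bz\|_2$.

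We can write $\bz=c\,x^\perp+q'\bt+O(K\e)$, where $c=O(K\eta)$ is constant, and $q'=O(K\eta\langle Y\rangle^{-1})$ is supported in $r\ge\frac12$. Then
\[
\bz\cdot\nabla\bz=(c+q'/r)(\p_\theta\bz+\bz^\perp)+O(K\e|\nabla\bz|).
\]
Now test the equation with $\p_\theta\bz$. The viscous term and the term $c\bz^\perp$ drop out. By \eqref{Hardy}, \eqref{B} and \eqref{H2},
\[
\|\p_\theta\bz\|_2\le CK\eta\|\p_\theta\bz\|_2+CK\e\|\nabla\bz\|_2\le CK\eta\|\p_\theta\bz\|_2 .
\]
Hence $\p_\theta\bz=0$, and then $\bz=0$.
\end{proof}

\section{Floquet instability of the linearized Prandtl equation}

\subsection{The evolution problem and the set $\mathcal U$}

For a potential $U(t,Y)$ with $\|U(t)\|_*$ locally bounded, we consider
\begin{equation}\label{P}
\p_tu=\p_Y^2u+V[U]u,\qquad u(t,0)=0 .
\end{equation}
This equation is invariant under the parabolic scaling $U\mapsto a^2U(a^2t,aY)$. Adding a real function of $t$ to $U$ multiplies $u$ by a factor of modulus one.

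We use the spaces
\[
X=L^2\big(\R_+,(1+Y)^{-6}dY\big),\qquad \mathcal H_\kappa=L^2(\R_+,e^{-2\kappa Y}dY),
\]
and the subspace $X^1\subset X$ with norm
\[
\|u\|_{X^1}=\|u\|_X+|u'(0)|+\sup_{0<Y\le1}Y^{-5/4}|u(Y)-u'(0)Y| .
\]
The Dirichlet heat semigroup $e^{t\p_Y^2}$ has norm at most $e^{\kappa^2t}$ on $\mathcal H_\kappa$, and at most $C(1+t)^{3/2}$ on $X$. For $t\le1$, it maps $X$ to $X^1$ with norm at most $Ct^{-7/8}$.

By \eqref{Hardy}, iteration of Duhamel's formula defines the propagator $S_U(t,s)$ of \eqref{P} on $X$ and on $\mathcal H_\kappa$. For $t>s$ it maps $X$ to $X^1$. In each of these operator norms it depends holomorphically on $U$, with respect to $\sup_t\|U(t)\|_*$.

Introduce the dipole
\[
D(t,Y)=\frac1t\,\Theta\Big(\frac Y{\sqrt t}\Big),\qquad\Theta(\xi)=\frac{\xi}{2\sqrt\pi}e^{-\xi^2/4}.
\]
For $f\in\mathcal S$, we have $U_f(t)=\int_0^\infty f(t-s)D(s)\,ds$. Using this formula for $Y\le1$ and \eqref{Stokes} for $Y\ge1$, we get
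\begin{equation}\label{decay}
|U_f|+Y|\p_YU_f|\le C\|f\|_\infty e^{-Y/2}.
\end{equation}
For $\re\mu>0$, define on $L^2(\T\times\R_+)$
\[
\mathcal R_0(\mu)=(\mu+\p_t-\p_Y^2)^{-1},\qquad K_f(\mu)=V[U_f]\,\mathcal R_0(\mu),
\]
with the Dirichlet condition at $Y=0$. By \eqref{decay}, $V[U_f]$ is the norm limit of its restrictions to bounded intervals of $Y$. Hence $K_f(\mu)$ is compact. It is holomorphic in $\mu$, and $\|K_f(\mu)\|\le C\|f\|_\infty/\re\mu$.

\begin{Definition}
The set $\mathcal U$ consists of those $f\in\mathcal S$ for which $I-mK_f(\mu)$ is not invertible for some $m>0$ and some $\mu$ with $\re\mu>0$.
\end{Definition}

By the analytic Fredholm theorem, for fixed $m$ these values of $\mu$ are isolated. We shall use the following form of Rouch\'e's theorem several times.

\begin{Lemma}\label{Rouche}
Let $G,G'$ be operator-valued functions, holomorphic near a closed disk $\Delta$. Suppose that $\|(I-G)^{-1}\|\le N$ on $\p\Delta$, and that $I-G$ is not invertible at some interior point. If $\sup_\Delta\|G-G'\|<1/(2N)$, then $\|(I-G')^{-1}\|\le2N$ on $\p\Delta$, and $I-G'$ is not invertible at some interior point.
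\end{Lemma}

\begin{proof}
The bound on $\p\Delta$ follows from a Neumann series. If $I-G'$ were invertible throughout $\Delta$, the maximum principle would extend this bound to $\Delta$. A second Neumann series would then invert $I-G$ everywhere in $\Delta$.
\end{proof}

\begin{Lemma}\label{criterion}
Let $f\in\mathcal S$ and $m,\kappa>0$. If \eqref{P} with $U=mU_f$ has a solution such that $\limsup_{t\to\infty}t^{-1}\log\|u(t)\|_{\mathcal H_\kappa}>\kappa^2$, then $f\in\mathcal U$.
\end{Lemma}

\begin{proof}
The operator $V[U]e^{t\p_Y^2}$ is compact on $\mathcal H_\kappa$ for $t>0$. By Duhamel's formula, so is $S_U(2\pi,0)-e^{2\pi\p_Y^2}$. The spectral radius of $S_U(2\pi,0)$ exceeds $e^{2\pi\kappa^2}$, so it is attained at an eigenvalue $e^{2\pi\mu}$ with $\re\mu>\kappa^2$. The corresponding solution is $e^{\mu t}\tilde u(t)$, where $\tilde u$ is periodic and
\[
\tilde u(t)=\int_0^\infty e^{-\mu s}e^{s\p_Y^2}\big(V[U]\tilde u\big)(t-s)\,ds .
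\]
By \eqref{Hardy} and \eqref{decay}, $V[U]$ maps $\mathcal H_{\kappa'}$ to $\mathcal H_{\max(\kappa'-1/2,0)}$. Applying the formula finitely many times gives $\tilde u\in L^2(\T\times\R_+)$. Then $F=V[U]\tilde u$ is nonzero, and $F=mK_f(\mu)F$.
\end{proof}

\subsection{A growing self-similar solution}

\begin{Lemma}\label{mode}
If $m$ is large, then \eqref{P} with $U=mD$ has a solution $t^\sigma w(Y/\sqrt t)$ with $0\ne w\in L^2(\R_+)$ and $\re\sigma>3$.
\end{Lemma}

\begin{proof}
{\bf Step 1. Reduction to a local system.}
We use an auxiliary unknown in the manner of \cite{DGV}. Let $\mathcal D=\p_t+iU-\p_Y^2$, and suppose that
\begin{equation}\label{bc}
\mathcal Db=c,\qquad \mathcal Dc=2iU_{YY}b,\qquad b_Y(t,0)=c(t,0)=0 .
\end{equation}
Put $a=\int_0^Yb\,dY'$ and $u=c+iU_Ya$. Then $\p_Y\mathcal Da=u$, and $\mathcal Da=-b_Y=0$ at $Y=0$. Hence $\mathcal Da=\int_0^Yu\,dY'$. Since $U_Y$ solves the heat equation,
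\[
\mathcal Du=\mathcal Dc+iU_Y\mathcal Da-2iU_{YY}b=iU_Y\int_0^Yu\,dY' .
\]
Thus $u$ solves \eqref{P}.

We look for $b=t^{\sigma+1}e^{-\xi^2/8}\mathsf b(\xi)$ and $c=t^\sigma e^{-\xi^2/8}\mathsf c(\xi)$, where $\xi=Y/\sqrt t$. Then \eqref{bc} becomes
\[
(\sigma+1+\Lambda)\mathsf b=\mathsf c,\qquad(\sigma+\Lambda)\mathsf c=2im\Theta''\mathsf b,\qquad\mathsf b'(0)=\mathsf c(0)=0,
\]
where $\Lambda=-\p_\xi^2+\xi^2/16+1/4+im\Theta$.

\smallskip\noindent{\bf Step 2. The limit $m\to\infty$.}
The function $\Theta$ has a unique maximum, at $\xi=\sqrt2$, and $\Theta''(\sqrt2)=-2a_0<0$. Set
\[
h=(ma_0)^{-1/4},\qquad\xi=\sqrt2+hz,\qquad\sigma=-im\Theta(\sqrt2)+h^{-2}\lambda .
\]
Then $h^2(\sigma+\Lambda)=\lambda+H_h$, where
\[
H_h=-\p_z^2-iW_h+h^2\Big(\frac{\xi^2}{16}+\frac14\Big),\qquad W_h=\frac{\Theta(\sqrt2)-\Theta(\xi)}{a_0h^2}.
\]
We have $W_h\to z^2$ locally uniformly, and $W_h\ge C^{-1}\min(z^2,h^{-2})$. The system is equivalent to $\mathsf b=G_h(\lambda)\mathsf b$, with the compact operator
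\[
G_h(\lambda)=(\lambda+h^2+H_h^N)^{-1}(\lambda+H_h^D)^{-1}\,\frac{2i\Theta''}{a_0}.
\]
The superscripts indicate the Neumann and Dirichlet conditions at $\xi=0$. We regard $G_h$ as an operator on $L^2(\R_z)$, by restriction and extension by zero.

Let $\lambda$ range over a compact subset of $\{\re\lambda>0\}$. Both resolvents exist there, because the numerical range of $H_h$ lies in the closed fourth quadrant. If $y$ is either resolvent applied to $F$, the real and imaginary parts of the energy identity give
\[
\|y\|_2^2+\|y'\|_2^2+\int W_h|y|^2\le C\|F\|_2^2 .
\]
Suppose that $h\to0$, $\lambda_h\to\lambda$ and $F_h\rightharpoonup F$. This bound makes the functions $y_h$ precompact in $L^2$, and every limit equals $(\lambda+H_0)^{-1}F$, where $H_0=-\p_z^2-iz^2$. It follows that
\[
G_h(\lambda)\to G_0(\lambda)=-4i(\lambda+H_0)^{-2}
\]
in operator norm, locally uniformly in $\lambda$.

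The operator $H_0$ has the eigenfunction $\exp(-e^{-i\pi/4}z^2/2)$, with eigenvalue $e^{-i\pi/4}$. Since $(2e^{-i\pi/4})^2=-4i$, the operator $I-G_0$ is not invertible at $\lambda=e^{-i\pi/4}$. This point is isolated, by the analytic Fredholm theorem. By Lemma \ref{Rouche}, $I-G_h$ has a kernel at some $\lambda_h\to e^{-i\pi/4}$. Thus $\re\sigma\to\infty$ as $m\to\infty$.

\smallskip\noindent{\bf Step 3. The solution is not zero.}
We obtain $u=t^\sigma w(\xi)$ with $w\in L^2$. If $u=0$, then $\mathcal Da=0$ and $a(t,0)=0$. Since $U$ is real and $a$ is bounded in $Y$, the maximum principle shows that $\sup_Y|a|$ is non-increasing in $t$. But this supremum is a multiple of $t^{\re\sigma+3/2}$. Hence $a=0$ and $\mathsf b=0$, a contradiction.
\end{proof}

Fix such an $m$ until the end of Section \ref{closing}. Let $R_tu(\xi)=u(\sqrt t\,\xi)$. The operators $e^{\tau\cA}=R_{e^\tau}S_{mD}(e^\tau,1)$ form a strongly continuous semigroup on $X$, with generator
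\[
\cA=\p_\xi^2+\tfrac12\xi\p_\xi+mV[\Theta].
\]
For $t\ge1$ we have $\|R_t\|_{X\to X}\le t^{5/4}$. So the corresponding semigroup with $m=0$ is bounded by $Ce^{3\tau}$, and it differs from $e^{\tau\cA}$ by a compact operator. By Lemma \ref{mode}, the growth bound $\sigma_*$ of $e^{\tau\cA}$ exceeds $3$.

Consequently, the line $\re\sigma=\sigma_*$ carries a nonempty finite set of eigenvalues of finite multiplicity, separated from the rest of the spectrum; see \cite[Section V.3]{EN}. Let $\Pi$ be their spectral projection and $E=\Pi X$. There is $\delta_0\in(0,\frac18]$ such that, for every $\delta>0$,
\begin{equation}\label{gap}
\begin{aligned}
\|e^{\tau\cA}(I-\Pi)\|&\le Ce^{(\sigma_*-2\delta_0)\tau}&&(\tau\ge0),\\
\|e^{\tau\cA}\Pi\|&\le C_\delta e^{\sigma_*\tau+\delta|\tau|}&&(\tau\in\R).
\end{aligned}
\end{equation}

If $u$ solves \eqref{P} with $U=mD+Z$, then $w(\tau)=R_tu(t)$, with $t=e^\tau$, solves
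\begin{equation}\label{Q}
\p_\tau w=(\cA+Q(\tau))w,\qquad Q(\tau)=V[tR_tZ(t)],\qquad\|Q(\tau)\|\le3t\|Z(t)\|_* .
\end{equation}
The next lemma is a version of Levinson's asymptotic integration.

\begin{Lemma}\label{Lev}
Let $\|Q^-(\tau)\|\le Ne^{-\tau}$ for $\tau\ge0$, and $\|Q^+(\tau)\|\le Ne^\tau$ for $\tau\le0$. There are operators $W^-:X\to E$ and $W^+:E\to X$ with the following properties. Each $W^\pm$ depends only on $Q^\pm$, holomorphically in these weighted norms, and $W^\pm=\Pi+O(N)$ as $N\to0$. If $\|Q^0(\tau)\|\le Ne^{-T}$, then the propagator $G_T$ of
\[
\cA+Q^-(\tau)+Q^+(\tau-T)+Q^0(\tau)
\]
from $\tau=0$ to $\tau=T$ satisfies
\[
\|G_T-W^+e^{T\cA}W^-\|\le C_Ne^{(\sigma_*-\delta_0/2)T}.
\]
\end{Lemma}

\begin{proof}
Let $G^\pm$ be the propagators of $\cA+Q^\pm$. All the perturbations have integral at most $CN$. By Gronwall's inequality, all the propagators involved are bounded by $C_\delta e^{(\sigma_*+\delta)(\tau-\tau')}$. Define
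\begin{align*}
W^-&=\Pi+\int_0^\infty e^{-\tau\cA}\Pi\,Q^-(\tau)G^-(\tau,0)\,d\tau=\lim_{\tau\to\infty}e^{-\tau\cA}\Pi G^-(\tau,0),\\
W^+&=\Pi+\int_0^\infty G^+(0,-\tau)Q^+(-\tau)e^{-\tau\cA}\Pi\,d\tau .
\end{align*}
The integrals converge by \eqref{gap}. In Duhamel's formula, split $e^{\tau\cA}$ into its parts on the ranges of $\Pi$ and $I-\Pi$. This gives
\begin{align*}
G^-(\tau,0)&=e^{\tau\cA}W^-+O(e^{(\sigma_*-2\delta_0)\tau}),\\
G^+(0,-\tau)&=W^+e^{\tau\cA}\Pi+O(e^{(\sigma_*-2\delta_0)\tau}).
\end{align*}
On $[0,T/2]$, the terms $Q^+$ and $Q^0$ are $O(e^{-T/2})$. The same is true of $Q^-$ and $Q^0$ on $[T/2,T]$. Hence
\[
G_T=G^+(0,-T/2)\,G^-(T/2,0)+O(Te^{(\sigma_*+\delta-1/2)T}).
\]
The lemma follows by taking $\delta$ small.
\end{proof}

\subsection{Excitation of the growing mode}

For real $g\in C_c^\infty(0,1)$, let $U^g(t)=\int_0^tg(s)D(t-s)\,ds$. If $\int g=m$, then $\|U^g(t)-mD(t)\|_*\le Ct^{-2}$ for $t\ge1$. Thus \eqref{Q} and Lemma \ref{Lev} define an operator $W_g^-$.

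Before the pulse, $u=Y$ is a solution of \eqref{P}. We need a pulse which turns it into a growing mode. We first find a small burst which turns it into a dipole.

\begin{Lemma}\label{burst}
There is a real $\varphi\in C_c^\infty(0,1)$, with $\int\varphi=\int t\varphi=0$, and a number $\mathfrak m\ne0$, such that $u(t)=S_{U^\varphi}(t,0)Y$ satisfies
\[
t\,R_t\big(u(t)-Y\big)\to\mathfrak m\,\Theta\quad\text{in }X\qquad\text{as }t\to\infty .
\]
\end{Lemma}

\begin{proof}
Let $\varphi\ne0$ have the two vanishing moments, and put $U=U^\varphi$. Then
\begin{equation}\label{tail}
|U|+Y|U_Y|\le C(1+t)^{-3}e^{-Y^2/(16(1+t))}.
\end{equation}
In the norm $\sup|u|/Y$, the heat semigroup is a contraction and $V[U]$ has norm at most $\|U\|_*$. Hence $|u|\le CY$ for all $t$. The source $F=V[U]u$ therefore satisfies
\[
\int_0^\infty Y|F|\,dY\le C(1+t)^{-3/2},\qquad\|F(t)\|_\infty\le C(1+t)^{-5/2}.
\]
The Dirichlet heat kernel $G$ obeys $|G(t,Y,Y')|\le CY'/t$ and $\p_{Y'}G|_{Y'=0}=D$. In Duhamel's formula for $u-Y$, the times $s>t/2$ contribute $O(t^{-3/2})$. For $s<t/2$ we use dominated convergence. This gives the asserted limit, pointwise and boundedly, with
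\[
\mathfrak m=\int_0^\infty\!\!\int_0^\infty Y\,V[U]u\,dY\,dt .
\]

Replace $\varphi$ by $a\varphi$, with $a$ real and small. Then $u=Y+au_1+O(a^2Y)$, where $(\p_t-\p_Y^2)u_1=V[U]Y$. Hence $\mathfrak m=a\mathfrak m_1+a^2\mathfrak m_2+O(a^3)$, and it suffices to show that $\mathfrak m_2\ne0$. Integration by parts gives
\[
\mathfrak m_2=\iint Y\,V[U]u_1=-i\iint u_1\Big(2YU+\int_Y^\infty U\,dY'\Big).
\]
Take the Fourier transform in $t$, with frequency $\omega$, and put $\beta=\sqrt{i\omega}$. Then $\hat U=\hat\varphi e^{-\beta Y}$ and $\hat u_1=-i\hat\varphi\,P(Y)e^{-\beta Y}$, where $2\beta P'-P''=Y+\beta Y^2/2$ and $P(0)=0$. Thus
\[
P=\frac{Y^3}{12}+\frac{3Y^2}{8\beta}+\frac{3Y}{8\beta^2}.
\]
Since $\hat\varphi=O(\omega^2)$ at the origin, Plancherel's theorem applies. After scaling $Y$, it gives
\[
\mathfrak m_2=-\frac1{2\pi}\int_\R\frac{|\hat\varphi|^2}{|\omega|^{5/2}}\int_0^\infty p_\pm(Y)e^{-\sqrt2\,Y}\,dY\,d\omega .
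\]
Here the sign is that of $\omega$, and, with $\beta=e^{\pm i\pi/4}$,
\[
p_\pm=P(Y)(2Y+\beta)=\frac{Y^4}6+\Big(\frac\beta{12}+\frac{3\bar\beta}4\Big)Y^3+\Big(\frac38+\frac{3\bar\beta^2}4\Big)Y^2+\frac{3\bar\beta}8Y .
\]
Every coefficient has positive real part. Hence $\re\mathfrak m_2<0$.
\end{proof}

\begin{Lemma}\label{input}
There is a real $g\in C_c^\infty(0,1)$, with $\int g=m$, such that
\[
e_*:=W_g^-S_{U^g}(1,0)Y\ne0 .
\]
\end{Lemma}

\begin{proof}
Take any $g_0\in C_c^\infty(\frac12,1)$ with $\int g_0=m$, and let $\Gamma=W^-_{g_0}S_{U^{g_0}}(1,\frac12)$. We claim that $\Gamma\ne0$. The limit formula for $W^-$ gives
\[
e^{\tau\cA}\Gamma=W^-_{(\tau)}\,R_{e^\tau}\,S_{U^{g_0}}(e^\tau,\tfrac12),
\]
where $W^-_{(\tau)}$ is associated with $Q^-(\tau+\cdot)$. For large $\tau$, the operator $W^-_{(\tau)}=\Pi+O(e^{-\tau})$ is nonzero.

On $L^2(\R_+)$, the adjoint of $S_{U^{g_0}}$ is the propagator of a heat equation with a bounded perturbation. It is injective, by backward uniqueness \cite{LM}. Thus $S_{U^{g_0}}$ has dense range in $L^2$, and therefore in $X$. This proves the claim.

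If $\Gamma Y\ne0$, we take $g=g_0$. Suppose that $\Gamma Y=0$. By uniqueness for the Laplace transform in the variable $Y^2$, the functions $D(s,\cdot)$ with $0<s<\frac12$ span a dense subspace of $X$. Choose $t_0\in(0,\frac12)$ with $\Gamma D(\frac12-t_0)\ne0$. For small $\rho>0$, set
\[
g(t)=g_0(t)+\rho^{-2}\varphi\big((t-t_0)/\rho^2\big),
\]
where $\varphi$ is given by Lemma \ref{burst}. By that lemma and parabolic scaling,
\[
S_{U^g}(\tfrac12,0)Y=Y+\rho^3\mathfrak m\,D(\tfrac12-t_0)+o(\rho^3)\quad\text{in }X .
\]
By \eqref{tail}, $\|U^g(t)-U^{g_0}(t)\|_*\le C\rho^4t^{-3}$ for $t\ge\frac12$. Hence $W^-_gS_{U^g}(1,\frac12)=\Gamma+O(\rho^4)$. We conclude that
\[
e_*=\rho^3\mathfrak m\,\Gamma D(\tfrac12-t_0)+o(\rho^3),
\]
which is nonzero for small $\rho$.
\end{proof}

\subsection{Closing the period}\label{closing}

\begin{Proposition}\label{example}
There is $f_*\in\mathcal S$ such that $S_{U_{f_*}}(2\pi,0)$ has an eigenvector in $X$ whose eigenvalue has modulus greater than one.
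\end{Proposition}

\begin{proof}
We use two pulses in each period. For $t_1\in(0,2\pi)$ and small $\ell>0$, let
\[
f_\ell(t)=\sum_{a\in\{0,t_1\}+2\pi\mathbb Z}\frac1\ell\,g\Big(\frac{t-a}\ell\Big),\qquad U(t)=\int_0^\infty f_\ell(t-s)D(s)\,ds,
\]
with $g$ from Lemma \ref{input}. Then $f_*=f_\ell-m/\pi$ belongs to $\mathcal S$, and $U=U_{f_*}+m/\pi$. The constant only changes a phase, so it suffices to study $S_U(2\pi,0)$.

\smallskip\noindent{\bf Step 1. From one pulse to the next.}
Rescale $[0,t_1]$ parabolically to $[0,1]$. The period becomes $p=2\pi/t_1>1$, and the pulses have width $\ell'=\ell/t_1$. For $0\le t\le1$, the potential is
\begin{gather*}
\frac1{\ell'}U^g\Big(\frac t{\ell'},\frac Y{\sqrt{\ell'}}\Big)+Z_p(t,Y)+Z'(t,Y),\qquad \|Z'(t)\|_*\le C\ell',\\
Z_p(t)=m\sum_{k\ge1}\big(D(t+kp)+D(t+kp-1)\big).
\end{gather*}
Here $Z_p+Z'$ is the contribution of the earlier pulses.

For complex $s$ with $|\im s|\le\re s$, we have
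\[
|D(s,Y)|+Y|D_Y(s,Y)|\le C\min(Y|s|^{-3/2},Y^{-2}).
\]
Summing over $k$, we find that $Z_p$ is holomorphic in the sector $|\im p|<\re p-1$, and that
\begin{equation}\label{Zp}
\sup_{0\le t\le1}\|Z_p(t)\|_*\le\frac C{\re p-1}.
\end{equation}

Let $u\in X^1$ be the datum at $t=0$. Treating the regions $\sqrt{\ell'}\xi\le1$ and $\sqrt{\ell'}\xi\ge1$ separately, we get
\[
\|R_{\ell'}u-\sqrt{\ell'}\,u'(0)\xi\|_X\le C\ell'^{\,5/8}\|u\|_{X^1}.
\]
We follow the solution through three time intervals.
\begin{itemize}
\item On $[0,\ell']$, after scaling by $\ell'$, the propagator is $S_{U^g}(1,0)+O(\ell')$.
\item On $[\ell',\frac12]$, we use $\tau=\log(t/\ell')$ and apply Lemma \ref{Lev} with $T=\log\frac1{2\ell'}$. The terms $Q^-$, $Q^+$ and $Q^0$ come, through \eqref{Q}, from $U^g-mD$, $Z_p$ and $Z'$ respectively. We write $W_p^+$ for the resulting operator $W^+$.
\item On $[\frac12,1]$, the propagator is $S_{mD+Z_p}(1,\frac12)+O(\ell')$, as an operator from $X$ to $X^1$.
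\end{itemize}
Define $\mathcal O_p=S_{mD+Z_p}(1,\frac12)R_{1/2}^{-1}W^+_p$, which maps $E$ to $X^1$. The solution at $t=1$ is then
\begin{equation}\label{rankone}
\sqrt{\ell'}\,u'(0)\,\mathcal O_pe^{T\cA}e_*+O\big(\ell^{\,1/2-\sigma_*+\delta_0/2}\big)\|u\|_{X^1}\qquad\text{in }X^1 .
\end{equation}
The same formula holds on $[t_1,2\pi]$, with $t_1$ replaced by $2\pi-t_1$. We denote the corresponding parameters by $\tilde p=2\pi/(2\pi-t_1)$ and $\tilde T$. Note that $\tilde T-T$ does not depend on $\ell$.

\smallskip\noindent{\bf Step 2. The choice of $t_1$.}
The span of $\{e^{T\cA}e_*:T\in\R\}$ is a nonzero invariant subspace of $E$. It therefore contains an eigenvector $e_0$ of $\cA$, with some eigenvalue $\sigma$. The function $\int_0^\xi e_0$ solves a linear third-order differential equation, and it vanishes at $0$ together with its first derivative. Hence $e_0'(0)\ne0$.

The function $p\mapsto(\mathcal O_pe_0)'(0)$ is holomorphic in the sector. By \eqref{Zp}, it tends to $2^\sigma e_0'(0)\ne0$ as $p\to+\infty$. Its zeros in $(1,\infty)$ are therefore isolated. We fix $t_1$ so that neither $p$ nor $\tilde p$ is a zero.

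With this choice, the function
\[
\Phi_p(T)=(\mathcal O_pe^{T\cA}e_*)'(0)
\]
is not identically zero, and neither is $\Phi_{\tilde p}$. Both are exponential polynomials whose exponents have real part $\sigma_*$. The product $\Phi_p(T)\Phi_{\tilde p}(\tilde T)$ is thus a nonzero exponential polynomial in $T$, whose exponents have real part $2\sigma_*$. Hence there are $c>0$ and a sequence $\ell\to0$ along which
\[
|\Phi_p(T)\Phi_{\tilde p}(\tilde T)|\ge c\,\ell^{-2\sigma_*}.
\]

\smallskip\noindent{\bf Step 3. The eigenvalue.}
Compose the two formulas \eqref{rankone}. For every $\delta>0$, we obtain on $X^1$
\[
S_U(2\pi,0)=\mathcal N+O(\ell^{\,1-2\sigma_*+\delta_0/2-\delta}),\qquad\|\mathcal N\|\le C_\delta\ell^{\,1-2\sigma_*-\delta}.
\]
The operator $\mathcal N$ has rank one. Its trace $\nu$ is a fixed nonzero multiple of $\ell\,\Phi_p(T)\Phi_{\tilde p}(\tilde T)$, so $|\nu|\ge c\,\ell^{1-2\sigma_*}$ along our sequence. On the circle $|z-\nu|=|\nu|/2$,
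\[
(z-\mathcal N)^{-1}=\frac1z+\frac{\mathcal N}{z(z-\nu)}=O\big(\ell^{-\delta}/|\nu|\big).
\]
Take $\delta=\delta_0/8$. The Riesz projections of $S_U(2\pi,0)$ and $\mathcal N$ for this circle then differ by $O(\ell^{\,\delta_0/8})$. For small $\ell$ they both have rank one. So $S_U(2\pi,0)$ has an eigenvalue of modulus at least $|\nu|/2>1$.
\end{proof}

\subsection{Openness and density}

\begin{Proposition}\label{dense}
The set $\mathcal U$ is open in $\mathcal S$ for the uniform norm, and dense for the $C^\alpha$ norm for every $\alpha<\frac12$.
\end{Proposition}

\begin{proof}
Openness follows from Lemma \ref{Rouche} and the bound
\[
\|K_f(\mu)-K_{f'}(\mu)\|\le C\|f-f'\|_\infty/\re\mu .
\]

For density, let $f_0\in\mathcal S$ and $\alpha<\alpha'<\frac12$. Set
\[
f(t)=f_0(t)+N^{-\alpha'}f_*(Nt),\qquad N\in\mathbb N .
\]
Then $f\to f_0$ in $C^\alpha$ as $N\to\infty$. We show that $f\in\mathcal U$ for large $N$.

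Consider the potential $N^{1+\alpha'}U_f$, and take $Nt$ and $\sqrt NY$ as new variables. After we subtract a real function of time, the potential becomes $U_{f_*}+Z$, where
\[
Z(t,Y)=N^{\alpha'}\big(U_{f_0}(t/N,Y/\sqrt N)-f_0(t/N)\big).
\]
Thus $Z$ is real, $|Z_Y|\le\epsilon_N$ and $|Z|\le\epsilon_NY$, with $\epsilon_N=CN^{\alpha'-1/2}\to0$.

By Proposition \ref{example}, we can fix $\kappa\in(0,\frac12]$ so that $\mathcal M=S_{U_{f_*}}(2\pi,0)$ has spectral radius $\rho>e^{2\pi\kappa^2}$ on $\mathcal H_\kappa$. Fix also $n\in\mathbb N$. Let $S_j$ be the propagator for $U_{f_*}+Z$ from time $2\pi nj$ to time $2\pi n(j+1)$. We claim that, on $\mathcal H_\kappa$ and uniformly in $j\ge0$,
\begin{equation}\label{blocks}
\|S_j-\mathcal M^n\|\le2e^{2\pi n\kappa^2}+o(1)\qquad\text{as }N\to\infty .
\end{equation}

The term $Z_Y\int_0^Y$ has norm at most $\epsilon_N/\kappa$, so it contributes $o(1)$. Let $T(t,s)$ be the propagator of $\p_Y^2-iZ$, and let $T_0(t,s)=e^{(t-s)\p_Y^2}$. Since $Z$ is real, both have norm at most $e^{\kappa'^2(t-s)}$ on every $\mathcal H_{\kappa'}$. By Duhamel's formula and $|Z|\le\epsilon_NY$, the difference $T-T_0$ is $O(\epsilon_N)$ as a map $L^2\to\mathcal H_\kappa$ and as a map $\mathcal H_\kappa\to\mathcal H_{2\kappa}$.

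By \eqref{decay}, $V_*=V[U_{f_*}]$ maps $\mathcal H_\kappa$ to $L^2$, and $\mathcal H_{2\kappa}$ to $\mathcal H_\kappa$. Thus $(T-T_0)V_*$ and $V_*(T-T_0)$ are $O(\epsilon_N)$ on $\mathcal H_\kappa$. Expand $S_j$ and $\mathcal M^n$ in powers of $V_*$. In every term of positive order, each factor $T$ is adjacent to a factor $V_*$, and can be replaced by $T_0$ with an error $o(1)$. The terms of order zero account for $2e^{2\pi n\kappa^2}$. This proves \eqref{blocks}.

As in Lemma \ref{criterion}, $\mathcal M$ is a compact perturbation of $e^{2\pi\p_Y^2}$. Let $\Pi'$ be the finite-rank spectral projection for its eigenvalues of modulus $\rho$. Choose $e^{2\pi\kappa^2}<\rho_1<\rho_2<\rho$ so that
\[
\|\mathcal M^n(I-\Pi')\|\le C\rho_1^n,\qquad\|\mathcal M^n\Pi'u\|\ge c\rho_2^n\|\Pi'u\| .
\]
For $N$ large, \eqref{blocks} gives $\|S_j-\mathcal M^n\Pi'\|\le C'\rho_1^n$, with $C'$ independent of $n$ and $j$. Take first $n$, and then $N$, large. Every $S_j$ then preserves the cone $\{\|(I-\Pi')u\|\le\|\Pi'u\|\}$, and on this cone
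\[
\|\Pi'S_ju\|\ge\tfrac12c\rho_2^n\|\Pi'u\|\ge\rho_1^n\|\Pi'u\| .
\]
So there is a solution whose growth rate in $\mathcal H_\kappa$ exceeds $\kappa^2$. In the original variables, its growth rate in $\mathcal H_{\kappa\sqrt N}$ exceeds $\kappa^2N$. Lemma \ref{criterion} gives $f\in\mathcal U$.
\end{proof}

\section{The long-wave limit of the linearized Navier--Stokes equations}

Fix $\varpi\in\mathcal S$, a closed disk $\Delta\subset\{\re\mu>0\}$, and a compact interval $\mathcal I\subset(0,\infty)$. Let $M$ be an integer with $m:=\eta M\in\mathcal I$. For $\mu\in\Delta$, define on $L^2(B)$
\[
\mathcal R(\mu)=(\mu-iM+\p_\theta+\e^2A)^{-1}\mathbb P,\qquad G(\mu)=-\big((\Omega-1)\p_\theta+\mathcal B\big)\mathcal R(\mu).
\]
The skew-adjoint operator $\p_\theta$ commutes with $\mathbb P$ and with $A\ge0$. By the spectral theorem, $\bz=\mathcal R(\mu)\mathbf F$ satisfies
\begin{equation}\label{res}
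\|\bz\|_2+\|(\p_\theta-iM)\bz\|_2+\e\|\nabla\bz\|_2\le C\|\mathbf F\|_2 .
\end{equation}

The operator $G(\mu)$ is compact and holomorphic in $\mu$. If $I-G(\mu)$ is not invertible, there is $\mathbf F\ne0$ with $\mathbf F=G(\mu)\mathbf F$. Then $\bz=\mathcal R(\mu)\mathbf F$ is nonzero, and \eqref{L} gives
\begin{equation}\label{eig}
\mathcal L\bz=(\mu-iM)\bz .
\end{equation}

To compare $G$ with $K_\varpi$, define $J:L^2(\T\times\R_+)\to L^2(B)$ by
\[
JF=(\e r)^{-1/2}e^{iM\theta}F(\theta,Y)\,\bt\quad\text{for }r>\tfrac12,\qquad JF=0\quad\text{for }r\le\tfrac12 .
\]
Then $\|J\|=1$, and $J^*J$ is multiplication by the indicator function of $\{Y<1/(2\e)\}$.

\begin{Proposition}\label{limit}
As $\eta\to0$ and $\e/\eta\to0$,
\[
\|G(\mu)-mJK_\varpi(\mu)J^*\|\to0,
\]
uniformly for $\mu\in\Delta$ and $m\in\mathcal I$.
\end{Proposition}

\begin{proof}
In this limit, $\eta M$ is bounded and $\e M\to0$. Let $\|\mathbf F\|_2\le1$ and $\bz=u\bt+v\bn=\mathcal R(\mu)\mathbf F$.

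\smallskip\noindent{\bf Step 1. The convective terms.}
By \eqref{base} and \eqref{res}, $(\Omega-1)\p_\theta\bz$ and the remainder $\mathbf r$ in \eqref{B} are $O(\eta)$ in $L^2$. In the main part of \eqref{B}, replacing $\p_\theta$ by $iM$ also produces an error $O(\eta)$, by \eqref{Hardy} and \eqref{res}. By \eqref{H2},
\[
\eta M\|qv\|_2\le C\e\|\p_\theta u\|_2\le C\e M .
\]
Hence $G(\mu)\mathbf F=mr^{-1}V[q]u\,\bt+o(1)$. We now use \eqref{qlim}, the relation $r=1-\e Y$, and the exponential decay of $q$ and $U_\varpi$. They give
\[
G(\mu)\mathbf F=mJ\,V[U_\varpi]\,J^*\mathcal R(\mu)\mathbf F+o(1),
\]
uniformly in $\mathbf F$. It remains to prove that
\begin{equation}\label{remain}
\big\|V[U_\varpi]\big(J^*\mathcal R(\mu)-\mathcal R_0(\mu)J^*\big)\big\|\to0 .
\end{equation}

\smallskip\noindent{\bf Step 2. The resolvent.}
Take any sequence of parameters tending to the limit, with $\mu_j\to\mu$, and any $\mathbf F_j$ with $\|\mathbf F_j\|_2\le1$. By \eqref{res}, the functions $u_j=J^*\mathcal R(\mu_j)\mathbf F_j$ are bounded in $H^1(\T\times(0,1/(2\e_j)))$, and they vanish at $Y=0$. Along a subsequence, $J^*\mathbf F_j\rightharpoonup F$, and $u_j\to u\in H^1_0(\T\times\R_+)$ in $L^2$ on bounded sets.

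For $\Phi\in C_c^\infty(\T\times(0,\infty))$, use the divergence-free test field
\[
\boldsymbol\phi_j=\nabla^\perp\big(\e^{1/2}e^{iM\theta}\Phi(\theta,Y)\big).
\]
Since $\e M\to0$, we have in $L^2(B)$
\begin{gather*}
\boldsymbol\phi_j=-J\Phi_Y+o(1),\qquad(\p_\theta-iM)\boldsymbol\phi_j=-J\Phi_{Y\theta}+o(1),\\
\e^2\Delta\boldsymbol\phi_j=-J\Phi_{YYY}+o(1).
\end{gather*}
Passing to the limit in the resolvent equation, we find that
\[
(\mu+\p_\theta-\p_Y^2)u-F
\]
does not depend on $Y$. The functions $u,u_\theta,u_Y,F$ are square integrable on the half-cylinder. Looking at each Fourier mode in $\theta$, we see that this expression must vanish. Thus $u=\mathcal R_0(\mu)F$.

The functions $\mathcal R_0(\mu_j)J^*\mathbf F_j$ have the same limit in $L^2$ on bounded sets. Both sequences are bounded in $L^2$, and $V[U_\varpi]$ is the norm limit of its restrictions to bounded sets. This proves \eqref{remain}.
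\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\bu^s$ be given by Proposition \ref{steady}.

(a) Fix $\eta$. The norm $\tn\cdot$ controls one more $\theta$-derivative than was used in \eqref{base}. Thus, along a subsequence $\e\to0$, we have $\Omega\to\Omega_0$, and $\Omega+\eta q$ converges locally uniformly, together with its $\theta$-derivative, to a positive Lipschitz function $Q(\theta,Y)$. This function equals $1+\eta\varpi$ at $Y=0$, and it tends exponentially to $\Omega_0$ as $Y\to\infty$.

In the limit, the vorticity equation becomes
\[
\p_Y\Big(QQ_\theta-Q_Y\int_0^YQ_\theta\,dY'-Q_{YY}\Big)=0 .
\]
The bracket vanishes, by the decay at infinity. We now follow Wood \cite{W}. In the variable $\psi=\int_0^YQ\,dY'$, the equation reads $2Q_\theta=(Q^2)_{\psi\psi}$. So $\int_0^{2\pi}Q^2d\theta$ is a bounded affine function of $\psi$, and hence a constant. This gives
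\[
\Omega_0^2=\frac1{2\pi}\int_0^{2\pi}(1+\eta\varpi)^2\,d\theta .
\]
The convergence in (a) follows from \eqref{base}.

For small $\e$ and $\eta$, the solution of \cite[Theorem 1.1]{FGLT} is within $C\e$ of $\Omega_0x^\perp+u_p^{(0)}\bt$ in $L^\infty$. By \cite[Corollary 2.4]{FGLT}, $|u_p^{(0)}|\le C\eta\langle Y\rangle^{-1}$. After decreasing $\eta_0$, Lemma \ref{unique} identifies this solution with $\bu^s$.

(b) Let $\bz$ be the difference between a solution and $\bu^s$. Since $\|\p_\theta\bz\|_2\le C\|\nabla\bz\|_2$, the energy identity and \eqref{energy} give
\[
\frac12\frac d{dt}\|\bz\|_2^2+\e^2\|\nabla\bz\|_2^2\le C\eta\e\|\nabla\bz\|_2^2 .
\]
If $\e\ge2C\eta$, Poincar\'e's inequality gives exponential decay.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The topological properties of $\mathcal U$ are given by Proposition \ref{dense}. Let $\varpi\in\mathcal U$, write $K=K_\varpi$, and suppose that $I-m_0K(\mu_0)$ is not invertible. Put $\gamma=\frac12\re\mu_0$. Choose a closed disk $\Delta$ centered at $\mu_0$, of radius less than $\min(\gamma,\frac12)$, on whose boundary $I-m_0K$ is invertible.

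Since $K$ is compact, $KJ^*J\to K$ in norm as $\e\to0$, uniformly on $\Delta$. By Lemma \ref{Rouche}, there is an interval $\mathcal I$ around $m_0$ such that, for $m\in\mathcal I$ and small $\e$, the operator $I-mKJ^*J$ has a uniformly bounded inverse on $\p\Delta$ and is not invertible at some interior point. The same is true of $I-mJKJ^*$, by the identity
\[
(I-ST)^{-1}=I+S(I-TS)^{-1}T .
\]

Now let $\eta$ and $\e/\eta$ be small. By Proposition \ref{limit} and Lemma \ref{Rouche}, for every integer $M$ with $\eta M\in\mathcal I$, the operator $I-G$ is not invertible at some point of $\Delta$. By \eqref{eig}, $\mathcal L$ has an eigenvalue in each of the disks $\Delta-iM$. These disks are disjoint and lie in $\{\re\lambda\ge\gamma\}$. There are at least $|\mathcal I|/\eta-1$ of them.

Finally, $\mathcal L$ has compact resolvent and generates an analytic semigroup. The unstable manifold theorem for the Navier--Stokes equations in a bounded domain therefore applies; see \cite{Y} and \cite[Chapter 5]{He}. It provides a manifold of solutions which converge to $\bu^s$ as $t\to-\infty$. Its dimension is the total multiplicity of the eigenvalues with positive real part. Any non-constant solution on this manifold shows that $\bu^s$ is unstable in $L^2(B)$.
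\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $m=m_0$, $\gamma$ and $\Delta$ be as in the preceding proof, and put $k=m/R$. Consider fields $e^{ikx}\bz(t,Y)$, where $\bz=(u,v)\in L^2(\T\times\R_+)$. Let $A_k$ and $\mathbb P_k$ be the Stokes operator and the Leray projection at wave number $k$.

For a divergence-free field vanishing at the wall, $v=-ik\int_0^Yu\,dY'$. The linearized convective terms are therefore
\[
\mathcal B_k\bz=-mV[U_\varpi]u\;\be_1+imU_\varpi v\;\be_2,\qquad\|U_\varpi v\|_2\le Ck\|u\|_2 .
\]
The operator $\mathcal R_k(\mu)=(\mu+\p_t+A_k)^{-1}\mathbb P_k$ is bounded from $L^2$ to $H^1$, uniformly for $k\le1$ and $\mu\in\Delta$. Hence $G_k=-\mathcal B_k\mathcal R_k$ is compact.

Set $JF=F\be_1$. Step 2 of the proof of Proposition \ref{limit} applies with the test fields $e^{ikx}(-\Phi_Y,ik\Phi)$. It gives $\|G_k-mJKJ^*\|\to0$ as $k\to0$, uniformly on $\Delta$. By Lemma \ref{Rouche}, for every large $R$ there are $\mu\in\Delta$ and $\mathbf F\ne0$ with $\mathbf F=G_k(\mu)\mathbf F$. Then $\bz=\mathcal R_k(\mu)\mathbf F$ is the required mode.
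\end{proof}

\end{document}
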